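# All sufficiently large connected graphs are antimagic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eccles proved that a graph with no isolated edge and at most one isolated vertex is antimagic if its average degree is at least 4182. We show that for large graphs, average degree slightly below 2 suffices. In particular, the Hartsfield–Ringel conjecture holds for all sufficiently large connected graphs, including trees. For graphs of every order we show that average degree 40 suffices, even with arbitrary real labels and vertex weights. This answers a question of Eccles.

## 1. Introduction

Graphs are finite and simple, and $[m]=\{1,\dots,m\}$. A graph with $m$ edges is *antimagic* if there is a bijection $f:E\to[m]$ for which the vertex sums $\sum_{e\ni v}f(e)$ are pairwise distinct. An antimagic graph has no isolated edge and at most one isolated vertex. Call a graph with these two properties *admissible*. Hartsfield and Ringel [8] conjectured in 1990 that every connected graph other than $K_2$ is antimagic.

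**Previous results.** Alon, Kaplan, Lev, Roditty and Yuster [1] proved that minimum degree $C\log n$ suffices for graphs on $n$ vertices. The best general degree conditions known to us are the following.

- Eccles [7]: every admissible graph of average degree at least 4182 is antimagic.
- Deng and Yu [6] (December 2026): every graph of minimum degree at least 7 is antimagic, even when prescribed real weights are added to the vertex sums.

Sparser graphs have been handled only in special classes. These include regular graphs [2, 3, 5], trees with at most one vertex of degree two [10, 11], and caterpillars [12]. The conjecture has remained open for trees.

**New results.**

**Theorem 1.** *There are constants $c>0$ and $n_0$ such that every admissible graph with $n\ge n_0$ vertices and at least $(1-c)n$ edges is antimagic. In particular, every sufficiently large connected graph is antimagic.*

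**Theorem 2.** *Let $G=(V,E)$ be an admissible graph of average degree at least 40. For every set $L$ of $|E|$ real numbers and every $g:V\to\mathbb R$, there is a bijection $f:E\to L$ for which the numbers $g(v)+\sum_{e\ni v}f(e)$ are pairwise distinct.*

Theorem 1 replaces 4182 by a constant smaller than 2 for large graphs, and proves the Hartsfield–Ringel conjecture with at most finitely many exceptions. We do not compute $n_0$, and we do not settle the conjecture for smaller graphs.

Theorem 2 replaces 4182 by 40 for all orders. It also answers Question 2 of [7], which asks whether some constant average degree suffices for every set of positive integer labels.

Some density hypothesis is needed in Theorem 1, because of a known obstruction (see [4]). Take the disjoint union of $K_{1,s}$, where $s\ge2$, and $t$ paths with two edges. Every label is the sum at a leaf, so the $t$ path centres need distinct sums above $m=s+2t$. This forces $tm+t(t+1)/2\le 2tm-t(2t-1)$, that is, $t\le 2s+1$. Taking $t=2s+2$ gives admissible graphs that are not antimagic, with average degree tending to $10/7$.

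**Method.** Theorem 2 is proved by exchanging labels. The same argument proves Theorem 1 when few vertices have degree greater than one. Otherwise, we reserve a random set of possible sums. A hypergraph matching theorem gives a labelling in which almost all sums are distinct and avoid the reserve. We then use the reserve to remove the remaining coincidences one at a time.

Controlling sums through a star forest, and setting aside a class of sums, are ideas used in [7]. Combining a nearly perfect matching with a random reserve is a standard strategy in probabilistic design theory.

## 2. Notation and tools

A *labelling* is a bijection $f:E\to L$, where $|E|=m$. Put $s_f(v)=g(v)+\sum_{e\ni v}f(e)$. From Section 4 onwards, $L=[m]$ and $g=0$.

A *tie* is a pair of distinct vertices with equal sums. A change of labelling *creates* a tie if the pair is tied after the change but not before. It *destroys* a tie in the opposite case.

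*Swapping* two edges exchanges their labels. *Rotating* distinct edges $(e_0,e_1,e_2)$ gives them the labels $f(e_1),f(e_2),f(e_0)$ respectively. For distinct vertices $a,b$, put
$$\chi_{ab}(e)=\mathbf 1[a\in e]-\mathbf 1[b\in e].$$

**Lemma 3.** *Fix a labelling $f$, an edge $e_0$ and distinct vertices $a,b$. Write $\chi=\chi_{ab}$.*

1. *If $\{a,b\}$ is a tie and $\chi(e_1)\ne\chi(e_0)$, then swapping $e_0,e_1$ destroys it.*
2. *Swapping $e_0,e_1$ creates the tie $\{a,b\}$ for at most two edges $e_1$, and for at most one with any given value of $\chi(e_1)$.*
3. *At most $9m$ rotations $(e_0,e_1,e_2)$ create the tie $\{a,b\}$.*

*Proof.* A swap changes $s_f(a)-s_f(b)$ by $(\chi(e_0)-\chi(e_1))(f(e_1)-f(e_0))$. This gives the first two statements. A rotation changes it by
$$(\chi(e_2)-\chi(e_0))f(e_0)+(\chi(e_0)-\chi(e_1))f(e_1)+(\chi(e_1)-\chi(e_2))f(e_2).$$
Fix one of the nine values of $(\chi(e_1),\chi(e_2))$. Either the change is identically zero, or creating the tie imposes a nontrivial linear equation on $(f(e_1),f(e_2))$. Such an equation has at most $m$ solutions. ∎

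Apart from the bounded differences inequality [13], we use one external result. A *fractional matching* of a hypergraph is a nonnegative weighting of its edges in which the edges containing any one vertex have total weight at most 1.

**Theorem 4** (Kahn's form [9] of the Frankl–Rödl–Pippenger theorem). *For every $k$ and $\eta>0$ there is $\xi>0$ with the following property. Suppose that a hypergraph with edges of size at most $k$ has a fractional matching of total weight $w$, in which the edges containing any two given distinct vertices have total weight at most $\xi$. Then it has a matching with at least $(1-\eta)w$ edges.*

## 3. Arbitrary labels

**Proposition 5.** *Let $G=(V,E)$ have $m$ edges. Let $U$ be a set of $N$ vertices such that $\chi_{uv}$ is nonconstant on $E$ for all distinct $u,v\in U$. Suppose that either*

*(a) $U=V$ and $m\ge20N$, or*

*(b) $m\ge24N$.*

*Then for every set $L$ of $m$ reals and every $g:V\to\mathbb R$, some labelling has distinct sums on $U$.*

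*Proof.* In this proof, ties are counted only within $U$. Choose $f$ with the fewest ties, and suppose that $\{u,v\}$ is a tie.

**Bounding the degrees.** Suppose that some $x\in U$ has more than $3N$ edges to $V\setminus U$. Every $\chi_{ab}$ with $a,b\in U$ is constant on these edges. Choose an edge $e_0$ on which $\chi_{uv}$ takes a different value. Swapping $e_0$ with any of these edges destroys $\{u,v\}$.

A tie created by such a swap meets $e_0\cup\{x\}$. There are at most $3N$ such pairs, and by Lemma 3 each is created by at most one of the swaps. So some swap reduces the number of ties, a contradiction.

Hence all vertices of $U$ have degree less than $\Delta$, where $\Delta=N$ in case (a) and $\Delta=4N$ in case (b). Put
$$H=\frac{2mN}{m-2\Delta-4N}.$$
Then $H<3N$ in case (a) and $H\le4N$ in case (b). In both cases,
$$m\ge\Delta+16N+H.\tag{1}$$

**The first swap.** Define the *cost* of an edge $e^*$ to be the number of edges $e$ such that
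$$s_f(a)-f(e)+f(e^*)=s_f(b)\quad\text{for some }a\in e\cap U,\ b\in U.$$
Each triple $(e,a,b)$ determines at most one $e^*$, so the costs sum to at most $2mN$. For each non-isolated $y\in U$, fix an edge $e_y\ni y$ of least cost.

By symmetry, we may assume that some edge $e_0$ contains $v$ but not $u$. We choose $e_1$ subject to four conditions.

- (i) $e_1$ contains no vertex of $e_0\cap U$.
- (ii) $s_f(a)-f(e_0)+f(e_1)\ne s_f(b)$ for all $a\in e_0\cap U$ and $b\in U$.
- (iii) $e_1$ is none of the edges $e_y$.
- (iv) For $y\in e_1\cap U$, swapping $e_0,e_1$ does not create a tie between the ends of $e_y$.

The first three conditions exclude at most $2\Delta+2N+N$ edges. If $e_y=yy'$, then $\chi_{yy'}=1$ on all other edges at $y$. So by Lemma 3, condition (iv) excludes at most $N$ further edges. At least $m-2\Delta-4N$ edges remain, and we choose $e_1$ among them with cost at most $H$.

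Swap $e_0,e_1$. By (i), this destroys $\{u,v\}$. By (ii), every created tie contains some $y\in e_1\cap U$. By (iv), it has the form $\{y,b\}$ with $b\notin e_y$.

The at most two edges $e_y$ with $y\in e_1\cap U$ have cost at most $H$. By (i), (iii) and simplicity, they differ from $e_0$, from $e_1$ and from each other.

**At most two further swaps.** We treat these edges $e_y$ in turn. We swap $e_y$ with an edge $e$ such that $y\notin e$, the edge $e$ is not the other edge being treated, and the swap creates no tie.

To see that such an $e$ exists, let $S$ consist of the vertices of $U$ lying on $e_y$ or on an edge already swapped. Then $|S|\le8$. By Lemma 3, at most $16(N-1)$ choices of $e$ create a tie meeting $S$.

If a created tie $\{a,b\}$ avoids $S$, then exactly one of its vertices, say $a$, lies in $e$. The labels of $e$ and $e_y$, and the sums at $a$ and $b$, are still those given by $f$. Thus $s_f(a)-f(e)+f(e_y)=s_f(b)$, which happens for at most $H$ edges $e$. In total at most $\Delta+1+16(N-1)+H$ edges are excluded, and this is less than $m$ by (1).

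This swap destroys every tie $\{y,b\}$ with $b\notin e_y$, since $\chi_{yb}(e_y)=1$ and $\chi_{yb}(e)\le0$. So at the end, all ties created by the first swap have been destroyed. The resulting labelling has fewer ties than $f$, a contradiction. ∎

*Proof of Theorem 2.* By admissibility, no $\chi_{uv}$ is identically zero. No $\chi_{uv}$ is identically $1$ or $-1$, because $|E|\ge20|V|$ implies that no vertex lies in every edge. Apply Proposition 5(a). ∎

Call a vertex *inner* if its degree is at least two. Call an edge *inner* if both its ends are inner, and *pendant* otherwise.

**Corollary 6.** *An admissible graph with $m$ edges and at most $m/50$ inner vertices is antimagic.*

*Proof.* Let $U$ be the set of inner vertices. Choose a set $E'$ of $\lceil m/2\rceil$ edges containing at least two edges at each vertex of $U$. Label the other edges with $1,\dots,\lfloor m/2\rfloor$, and regard their contributions as vertex weights.

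For distinct $u,v\in U$, the function $\chi_{uv}$ takes both values $\pm1$ on $E'$. So Proposition 5(b) labels $E'$ with the remaining labels in such a way that the inner vertices have distinct sums. These sums exceed $m$. The leaves have distinct sums in $[m]$, and an isolated vertex has sum 0. ∎

## 4. A random reserve

In Sections 4–6, $G$ has $n$ vertices, $m$ edges, $N$ inner vertices and $q$ inner edges. It has no isolated vertex or isolated edge, and we assume that
$$q\ge m/100.$$
Asymptotic statements refer to $m\to\infty$ and are uniform in $G$.

Let $f_0:E\to[m]$ be a uniformly random labelling. Let $P$ be the set of labels it gives to pendant edges, and let $Q=[m]\setminus P$. Independently of $f_0$ and of each other, *mark* the positive integers, marking $t$ with probability
$$r(t)=\tfrac14\min\{1,|t-m|/m\}.$$
Let $R$ be the set of marked integers outside $P$. Let $T$ be the set of unmarked positive integers outside $P$. The set $R$ is the reserve.

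Put $\kappa(t)=q/m$ for $t\le m$, and $\kappa(t)=1$ for $t>m$. Then
$$\rho(t):=\Pr(t\in R)=\kappa(t)r(t),\qquad \tau(t):=\Pr(t\in T)=\kappa(t)(1-r(t))\ge 3/400.$$

We repeatedly use the usual comparison of sampling with and without replacement:

**(S)** Condition on the values of $f_0$ on boundedly many edges. The preimages under $f_0$ of boundedly many other distinct labels are then within total variation distance $O(1/m)$ of independent uniformly random edges.

For a finite set $A$ of nonnegative integers and $\ell\in[m]$, put
$$\phi_A(\ell)=\mathbf 1[A+\ell\subseteq R]-\prod_{a\in A}\rho(a+\ell).$$
Let $\alpha_0=\frac14\cdot100^{-5}\cdot64^{-4}$.

**Lemma 7.** *With probability $1-o(1)$, the following hold for all $A,A'\subseteq\{0,\dots,m^2\}$.*

**(R1)** *If $|A|\le4$, then at least $\alpha_0m$ labels $\ell\in Q$ satisfy $A+\ell\subseteq R$.*

**(R2)** *If $A,A'$ are disjoint and each has size at most two, then $\sum_{\ell\in[m]}\phi_A(\ell)\phi_{A'}(\ell)\le m^{2/3}$.*

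*Proof.* For (R1), at least $m/2-4$ labels $\ell$ satisfy $|a+\ell-m|\ge m/16$ for all $a\in A$. For such an $\ell$, we need at most five integers to lie outside $P$ and at most four to be marked. By (S), this has probability at least $4\alpha_0-O(1/m)$. So the expected count is at least $2\alpha_0m-O(1)$.

For (R2), the sets $A+\ell$ and $A'+\ell$ are disjoint. By (S), each summand has expectation $O(1/m)$.

Each of the two quantities depends on $f_0$ and on at most $4m$ marks. It changes by $O(1)$ when two labels are swapped or one mark is changed. By the bounded differences inequality, exposing first the permutation and then the marks, it deviates from its mean by more than $m^{2/3}/2$ with probability $\exp(-\Omega(m^{1/3}))$. There are only polynomially many choices of $A,A'$. ∎

For a labelling $f$ and an edge $e\ni y$, call
$$o_f(y,e)=s_f(y)-f(e)$$
an *offset* of $y$. Offsets lie in $\{0,\dots,m^2\}$, and different edges at one vertex give different offsets. Call $f$ *$\delta$-good* if it satisfies the following conditions.

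**(G1)** At most $\delta m$ vertices have their sum in $R$.

**(G2)** At most $\delta m$ pendant edges have their label in $Q$.

**(G3)** Every integer is an offset of at most $\delta m$ inner vertices.

Changing the labels of $k$ edges changes each of these counts by at most $2k$.

## 5. An almost antimagic labelling

**Lemma 8.** *Fix $\varepsilon>0$, and suppose that $N\le q+\varepsilon m$. With probability $1-o(1)$, there is a $6\varepsilon$-good labelling with at least $n-6\varepsilon m$ distinct vertex sums.*

*Proof.* Implicit constants in this proof may depend on $\varepsilon$. We modify $f_0$ on a star forest.

### Step 1: blocks

Let $K=\lceil2/\varepsilon\rceil$. At most $\varepsilon m$ vertices have degree greater than $K$. So there is a set $U_0$ of inner vertices, all of degree at most $K$, with $N-\varepsilon m\le|U_0|\le q$.

Take a minimal set of edges covering $U_0$. It is a star forest. Split it into its pendant edges $F_1$ and its inner edges $F_2$, where these terms refer to $G$. If either part has fewer than $\varepsilon m$ edges, remove the ends of its edges from $U_0$ and replace that part by the empty set. The remaining vertex set $U$ is covered by $F=F_1\cup F_2$, and
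$$N-5\varepsilon m\le|U|\le q.$$

Partition $F$ into *blocks* as follows. A component of $F$ with at least two edges and with centre in $U$ is a block. Every other edge of $F$ is a block by itself. Let $\mathcal B$ be the set of blocks.

For a block $B$, let $U_B$ be the set of vertices of $U$ on its edges. Let $\partial B$ be the set of edges outside $F$ that meet $U_B$, and put $\bar B=B\cup\partial B$. The sets $U_B$ partition $U$, and every edge meeting $U_B$ lies in $\bar B$. Also $|U_B|\le K+1$ and $|\bar B|=O(1)$.

Call blocks $B,B'$ *close* if $\bar B\cap\bar B'\ne\emptyset$. An edge lies in at most two of the sets $\bar B$. So each block is close to $O(1)$ blocks, including itself.

### Step 2: configurations and their weights

A *configuration* on $B$ is a vector $x\in[m]^{\bar B}$. Give it *mass* $\mu(x)=m^{-|\bar B|}$. Its *numbers* are its coordinates and the sums $s_x(v)=\sum_{e\ni v}x_e$ for $v\in U_B$. Call $x$ *proper* if its numbers are all different.

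Since $G$ is simple and the vertices of $U_B$ are inner, the numbers are given by distinct nonzero linear forms with coefficients in $\{0,1\}$. Any two of these forms are linearly independent. Hence, on each block:

- the improper configurations have mass $O(1/m)$;
- those with a given integer among their numbers have mass $O(1/m)$;
- those with two given distinct integers among their numbers have mass $O(1/m^2)$.

Call the coordinates $x_e$ with $e\in B$, and the sums $s_x(v)$, the *active* numbers of $x$. Each involves a coordinate in $B$. So even when the coordinates on $\partial B$ are fixed, only an $O(1/m)$ fraction of configurations have a given integer as an active number.

We introduce two kinds of *resources*.

- For $\ell\in[m]$ and $i\in\{1,2\}$ with $F_i\ne\emptyset$, there is a resource $(\ell,i)$. It is *available* if $\ell\in f_0(F_i)$.
- For $t\in[Km]$, there is a resource $(t,0)$. It is *available* if $t\in T$.

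The probability $\pi_z$ that a resource $z$ is available is $|F_i|/m$ or $\tau(t)$ respectively. It is bounded below by a positive constant. A configuration $x$ on $B$ *uses* $(x_e,i)$ for each $e\in B\cap F_i$, and uses $(s_x(v),0)$ for each $v\in U_B$.

For proper $x$, let $I_x$ be the event that $x$ agrees with $f_0$ on $\partial B$ and that all resources used by $x$ are available. By (S),
$$\Pr(I_x)=(1+O(1/m))\,m^{-|\partial B|}\prod_{z\text{ used by }x}\pi_z.$$
Define the random weight
$$w(x)=\mu(x)\,\mathbf 1_{I_x}/\Pr(I_x)$$
for proper $x$, and put $w(x)=0$ otherwise. Thus $\mathbb Ew(x)=\mu(x)$ for proper $x$, and always $w(x)=O(m^{-|B|})$.

Write $W(B)$ for the total weight of configurations on $B$, and $W(z)$ for the total weight of configurations using $z$. Define $W(B,z)$ and $W(z,z')$ by imposing both conditions. Only configurations agreeing with $f_0$ on $\partial B$ have positive weight, so in every outcome
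$$W(B)=O(1),\qquad W(B,z)=O(1/m).\tag{2}$$
For the same reason, if the blocks of $x$ and $x'$ are not close, then
$$\mathbb E[w(x)w(x')]=O(\mu(x)\mu(x')).\tag{3}$$

### Step 3: second moments

*Blocks.* We have $\mathbb EW(B)=1-O(1/m)$. Only pairs of proper configurations agreeing on $\partial B$ contribute to $\mathbb EW(B)^2$. There are at most $Z=m^{|\partial B|+2|B|}$ such pairs.

By (S), a pair with no common active number contributes $(1+O(1/m))/Z$. There are $O(Z/m)$ other pairs, each contributing $O(1/Z)$. So $\mathbb EW(B)^2\le1+O(1/m)$, and therefore
$$\mathbb E|W(B)-1|=O(m^{-1/2}).\tag{4}$$

*Resources.* We first show that
$$\mathbb EW(z)\le\pi_z+O(1/m).\tag{5}$$
For $z=(\ell,i)$ with $i\in\{1,2\}$, each edge of $F_i$ contributes at most $1/m$, which gives (5).

For $z=(t,0)$, let $X_1,X_2,\dots$ be independent and uniform on $[m]$. Then
$$\Pr(X_1+X_2=t)=\frac{\max\{0,m-|t-m-1|\}}{m^2}.$$
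For $d\ge3$,
$$\Pr(X_1+\dots+X_d=t)\le\max_{t'}\Pr(X_1+X_2+X_3=t')=\frac{3/4+O(1/m)}m.$$
Both expressions are at most $(1-r(t)+O(1/m))/m$. Summing over the vertices of $U$, and using $|U|/m\le q/m\le\kappa(t)$, proves (5).

Now fix any resource $z=(t,i)$. Call an ordered pair of proper configurations using $z$ *special* if their blocks are close, or if they have a common number other than $t$.

By (2), pairs on close blocks contribute $O(m)\cdot O(m^{-2})$ to $\mathbb EW(z)^2$. For the other special pairs we use (3). Over all blocks, the configurations $x$ using $z$ have mass $O(1)$. Given $x$, the configurations having both $t$ and another number of $x$ among their numbers have total mass $O(m)\cdot O(m^{-2})$. Therefore
$$\sum_{(x,x')\text{ special for }z}\mathbb E[w(x)w(x')]=O(1/m).\tag{6}$$

For a pair using $z$ that is not special, (S) gives
$$\Pr(I_x\cap I_{x'})=(1+O(1/m))\Pr(I_x)\Pr(I_{x'})/\pi_z.$$
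Hence $\mathbb EW(z)^2\le(\mathbb EW(z))^2/\pi_z+O(1/m)$. Also $W(z)=0$ unless $z$ is available. So, conditional on $z$ being available, $W(z)$ has mean at most $1+O(1/m)$ and variance $O(1/m)$. Writing $y_+=\max\{y,0\}$, we obtain
$$\mathbb E(W(z)-1)_+=O(m^{-1/2}).\tag{7}$$

*Pairs of resources.* Two proper configurations that both use distinct resources $z,z'$ form a special pair for $z$. Each configuration uses $O(1)$ resources, and there are $O(m)$ resources. So (6) gives
$$\mathbb E\sum_{z\ne z'}W(z,z')^2=O(1).\tag{8}$$

*Offsets.* The *offsets* of a configuration $x$ on $B$ are the integers $s_x(v)-x_e$, where $v\in U_B$ and $e\ni v$. They are nonzero linear forms in $x$, because $v$ is inner. Let $W^*(a)$ be the total weight of configurations having $a$ as an offset.

In $\mathbb E\sum_aW^*(a)^2$, each pair of close blocks contributes $O(1)$ by (2). Each other pair contributes $O(1/m)$ by (3). Thus
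$$\mathbb E\sum_aW^*(a)^2=O(m).\tag{9}$$

### Step 4: a matching

Set to zero the weight of every configuration that uses distinct resources $z,z'$ with $W(z,z')>m^{-1/2}$, or that has an offset $a$ with $W^*(a)>m^{1/2}$. Then go through the blocks and resources one at a time. Whenever the current total weight at one of them exceeds 1, scale down its configurations to make that total 1. Call the resulting weights $w'$.

The total weight lost is at most
$$m^{1/2}\sum_{z\ne z'}W(z,z')^2+m^{-1/2}\sum_aW^*(a)^2+\sum_B(W(B)-1)_++\sum_z(W(z)-1)_+.$$
By (4) and (7)–(9), this has expectation $O(m^{1/2})$. So the nonnegative variable $|\mathcal B|-\sum_xw'(x)$ has expectation $O(m^{1/2})$. By Markov's inequality, it is at most $m^{2/3}$ with probability $1-o(1)$. Assume that this holds.

Put $M=\lceil m^{2/3}\rceil$. Form a hypergraph whose vertices are the blocks, the resources, and new *tokens* $\langle a,j\rangle$ for $a\in[Km]$ and $j\in[M]$. For each $x$ with $w'(x)>0$ and each $j\in[M]$, include a hyperedge of weight $w'(x)/M$. It consists of the block of $x$, the resources used by $x$, and the tokens $\langle a,j\rangle$ for all offsets $a$ of $x$. Merge identical hyperedges, adding their weights.

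The hyperedges have bounded size. Each block or resource carries weight at most 1, and each token carries weight at most $m^{-1/6}$. By (2) and the deletions above, every pair of vertices carries weight $O(m^{-1/6})$. Theorem 4 therefore gives a matching covering all but $o(m)$ blocks.

For each covered block $B$, take a configuration $x$ giving its matching edge, and put $f(e)=x_e$ for $e\in B$. The labels so assigned to edges of $F_i$ are distinct members of $f_0(F_i)$. Assign the rest of $f_0(F_i)$ bijectively to the rest of $F_i$, and put $f=f_0$ outside $F$.

Then $f$ is a labelling whose pendant edges have label set $P$. So (G2) holds, and the leaves have distinct sums in $P$. The vertices in the sets $U_B$ of covered blocks have distinct sums in $T$. There are at most $5\varepsilon m+o(m)$ other vertices. Since $P,T,R$ are disjoint, this gives (G1) and the required number of distinct sums.

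Finally, the tokens ensure that each integer is an offset of at most $M$ chosen configurations. So it is an offset of at most $(K+1)M+5\varepsilon m+o(m)\le6\varepsilon m$ inner vertices. This is (G3). ∎

## 6. Removing a tie

This section is deterministic. Put $\psi(\theta)=10^{-8}\theta^4$, and define the absolute constants
$$\alpha=\alpha_0/100,\qquad\beta=\psi(\alpha),\qquad\gamma=\psi(\beta/2),\qquad\delta=\gamma^2/100.$$

**Lemma 9.** *Suppose that $m$ is sufficiently large and that (R1) and (R2) hold. Let $f$ be a $\delta$-good labelling with a tie. Then there is a labelling that differs from $f$ on at most 14 edges and whose ties form a proper subset of the ties of $f$.*

*Proof.* Call a labelling *nearby* if it differs from $f$ on at most 14 edges. Every nearby labelling is $2\delta$-good.

Call a vertex a *hub* if its degree is at least $m^{0.9}$, and *ordinary* otherwise. There are at most $2m^{0.1}$ hubs. In any labelling a hub has sum at least $m^{1.8}/2$, so a vertex tied with it has degree at least $m^{0.8}/2$. There are at most $4m^{0.2}$ such vertices. Consequently:

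**(H)** At most $8m^{0.3}$ pairs containing a hub can ever be ties.

Say that an edge $e$ *accepts* a label $\ell$ under a labelling $h$ if
$$o_h(y,e)+\ell\notin s_h(V)\quad\text{for every ordinary end }y\text{ of }e.$$
Put $A_h(e)=\{o_h(y,e):y\in e\}$. A sufficient condition for acceptance is $A_h(e)+\ell\subseteq R\setminus s_h(V)$.

**Claim A.** *Let $h$ be nearby. For any edges $e,e'$, there are at least $50\alpha m$ inner edges whose labels under $h$ are accepted by both $e$ and $e'$.*

Apply (R1) to $A=A_h(e)\cup A_h(e')$. This gives at least $100\alpha m$ labels $\ell\in Q$. By (G1), the set $A+\ell$ meets $s_h(V)$ for at most $8\delta m$ of them. By (G2), at most $2\delta m$ of them lie on pendant edges. The claim follows.

**Claim B.** *Let $h$ be nearby and let $\theta\in\{\alpha,\beta/2\}$. Let $X$ be a set of at least $\theta m$ inner edges, and let $Y$ be a set of at least $\theta m$ labels. Then $e$ accepts $\ell$ for at least $\psi(\theta)m^2$ pairs $(e,\ell)\in X\times Y$.*

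For each $e\in X$, at least $\theta m/2$ labels $\ell\in Y$ satisfy $|a+\ell-m|\ge\theta m/10$ for all $a\in A_h(e)$. For these labels, $\rho(a+\ell)\ge\theta/4000$. Therefore
$$\sum_{e\in X}\sum_{\ell\in Y}\prod_{a\in A_h(e)}\rho(a+\ell)\ge\frac{\theta^2m^2}{2}\Big(\frac\theta{4000}\Big)^2\ge3\psi(\theta)m^2.$$

By (G3), each set $A_h(e)$ meets $A_h(e')$ for at most $4\delta m$ inner edges $e'$. The Cauchy–Schwarz inequality, (R2) and the bound $|\phi_A|\le1$ give
$$\Big(\sum_{\ell\in Y}\sum_{e\in X}\phi_{A_h(e)}(\ell)\Big)^2
\le m\sum_{e,e'\in X}\sum_{\ell\in[m]}\phi_{A_h(e)}(\ell)\phi_{A_h(e')}(\ell)
\le m\big(m^{8/3}+4\delta m^3\big)\le5\delta m^4.$$

So at least $(3\psi(\theta)-\sqrt{5\delta})m^2$ pairs satisfy $A_h(e)+\ell\subseteq R$. By (G1), the set $A_h(e)+\ell$ meets $s_h(V)$ for at most $4\delta m^2$ of these pairs. Since $\sqrt{5\delta}+4\delta\le\gamma\le\psi(\theta)$, the claim follows.

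Call a label *mobile* if at least $\beta m$ inner edges accept it under $f$.

**Claim C.** *Fewer than $\alpha m$ labels are not mobile. Under any nearby labelling $h$, every mobile label is accepted by at least $\beta m/2$ inner edges.*

If at least $\alpha m$ labels were not mobile, they would contradict Claim B with $h=f$, $\theta=\alpha$ and $X$ the set of all inner edges.

For the second statement, let $S$ be the set of ends of edges on which $h\ne f$. Then $|S|\le28$. Suppose that an inner edge accepts $\ell$ under $f$ but not under $h$. Then either it has an ordinary end in $S$, or one of its offsets under $f$ equals $s_h(v)-\ell$ for some $v\in S$. By (G3), there are at most $28m^{0.9}+28\delta m\le\beta m/2$ such edges. This proves the claim.

**Claim D.** *Let $h$ be nearby, let $e$ be an edge with $h(e)$ mobile, and let $J$ be a set of at most four edges. There is a rotation $(e,e_1,e_2)$ with $e_1,e_2\notin J$ that creates no tie, and after which no ordinary end of $e$ is tied with an ordinary vertex outside $e$.*

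Let $X$ be the set of inner edges whose labels $e$ accepts. Let $Y$ be the set of labels of inner edges that accept $h(e)$. By Claims A and C, both sets have size at least $\beta m/2$. Claim B gives at least $\gamma m^2$ pairs $(e_1,e_2)$ of inner edges such that
$$e\text{ accepts }h(e_1),\qquad e_1\text{ accepts }h(e_2),\qquad e_2\text{ accepts }h(e).$$

Discard the $O(m^{1.9})$ pairs for which $e_1$ or $e_2$ lies in $J$, or for which two of the three edges coincide or share an ordinary vertex. Next discard the pairs whose rotation creates a tie containing a hub. By (H) and Lemma 3, there are $O(m^{1.3})$ of these.

For a remaining pair, ordinary vertices $y\in e$, $y_1\in e_1$ and $y_2\in e_2$ receive the new sums
$$o_h(y,e)+h(e_1),\qquad o_h(y_1,e_1)+h(e_2),\qquad o_h(y_2,e_2)+h(e).$$
None of these lies in $s_h(V)$. Discard the pair if ordinary ends of two different edges receive the same sum. There are three possibilities.

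- Equality of the first two expressions determines $e_2$ from $y,y_1,e_1$. This discards $O(m)$ pairs.
- Equality of the first and third determines $e_1$ from $y,y_2,e_2$. This discards $O(m)$ pairs.
- Equality of the last two determines $o_h(y_1,e_1)$ from $y_2,e_2$. By (G3), this discards at most $2m\cdot2\delta m$ pairs.

Since $4\delta<\gamma$, some pair survives. After its rotation, the only ordinary vertex that can be tied with an ordinary end of one of the three edges is the other end of that edge. The difference between those two sums has not changed. Vertices outside the three edges keep their sums. This proves Claim D.

**The first swap.** Let $\{u,v\}$ be a tie of $f$, and write $\chi=\chi_{uv}$. Since $G$ has no isolated vertex or edge, $\chi$ is not identically zero. Since $\sum_e\chi(e)f(e)=0$, it takes both values $1$ and $-1$.

Apply Claim A to two edges with these values. For one of the two, call it $e_0$, there is a set $X$ of at least $25\alpha m$ inner edges $e^*$ such that $e_0$ accepts $f(e^*)$ and $\chi(e^*)\ne\chi(e_0)$.

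Let $D$ consist of $e_0$ and the edges whose labels are not mobile. Then $|D|\le\alpha m+1$. For an inner vertex $y$ and an edge $e\ni y$, call $(y,e)$ *stuck* if all other edges at $y$ lie in $D$. The number of stuck pairs at $y$ is at most the number of edges of $D$ at $y$. So there are at most $2|D|$ stuck pairs.

Choose $e^*\in X$ satisfying the following conditions.

- (i) $e^*$ occurs in no stuck pair.
- (ii) Swapping $e_0,e^*$ creates no tie between the two ends of an edge that occurs in a stuck pair.
- (iii) Swapping $e_0,e^*$ creates no tie containing a hub.

By Lemma 3 and (H), these conditions exclude at most $6|D|+16m^{0.3}<25\alpha m$ edges, so a choice exists.

Swap $e_0,e^*$. This destroys $\{u,v\}$. Every created tie consists of ordinary vertices, by (iii). It also contains an end of $e^*$. Otherwise it would consist of an end of $e_0$ and a vertex whose sum is unchanged, which is impossible because $e_0$ accepts $f(e^*)$.

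**Destroying the created ties.** For each end $y$ of $e^*$, use (i) to choose an edge $e_y=yy'$ outside $D\cup\{e^*\}$.

Suppose that the swap created the tie $\{y,y'\}$. Then $y'$ is inner, since a leaf has a smaller sum than its inner neighbour. By (ii), the pair $(y',e_y)$ is not stuck. In this case also choose an edge at $y'$ outside $D\cup\{e_y\}$. This edge is not $e^*$, since $y'\notin e^*$.

Let $J$ be the set of the at most four edges chosen. They all still carry mobile labels. For every created tie, some edge of $J$ contains exactly one of its two vertices.

Apply Claim D to the edges of $J$ in turn. Each keeps its label until its turn. At most $2+4\cdot3=14$ edges are changed in total, so all labellings that occur are nearby. The rotations create no tie, and they destroy all ties created by the swap. Thus every final tie is a tie of $f$ other than $\{u,v\}$. ∎

## 7. Proof of Theorem 1

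Take $\delta$ from Section 6, and put $\varepsilon=\delta/200$ and $c=\varepsilon/2$. Let $G$ be a sufficiently large admissible graph with $m\ge(1-c)|V(G)|$ edges. Delete its isolated vertex, if it has one. This is harmless, since all other sums are positive.

The remaining graph has $n\le(1+\varepsilon)m$ vertices. Its leaves correspond bijectively to its pendant edges, so
$$N-q=n-m\le\varepsilon m.$$

If $N\le m/50$, apply Corollary 6. Otherwise $q\ge m/50-\varepsilon m\ge m/100$, and Sections 4–6 apply. By Lemmas 7 and 8, we can fix an outcome in which (R1) and (R2) hold and there is a $6\varepsilon$-good labelling with at least $n-6\varepsilon m$ distinct sums.

Starting from this labelling, apply Lemma 9 as long as a tie remains. After $j\le6\varepsilon m$ applications, at most $14j$ edges have changed. Each count in (G1)–(G3) is then at most
$$6\varepsilon m+28j\le174\varepsilon m<\delta m,$$
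so the labelling is still $\delta$-good.

Each application strictly refines the partition of the vertices by their sums, and so increases the number of distinct sums. After at most $6\varepsilon m$ applications, all $n$ sums are distinct. Hence $G$ is antimagic.

Finally, a connected graph on $n\ge\max\{3,1/c\}$ vertices is admissible and has at least $n-1\ge(1-c)n$ edges. ∎
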